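\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}\newtheorem{defn}[lemma]{Definition}

\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\BIS}{\#\textsc{BIS}}
\newcommand{\Temper}{\textnormal{\texttt{Temper}}}

\title{Polynomial-time Algorithms for Approximately Counting Independent Sets in Random Lifts of Bipartite Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
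No polynomial-time approximation scheme is known for counting the independent sets of a bipartite graph. We show that every bipartite graph becomes easy when it is randomly lifted. For each fixed bipartite multigraph and each choice of vertex activities, we give an FPRAS and a polynomial-time sampler for the hard-core model on almost all of its lifts. We assume nothing about the phase diagram: any number of phases may coexist, and they may be critical. The same theorem covers random regular and biregular bipartite graphs, with all degrees and all activities. The algorithm is a simulated tempering chain that inserts and deletes edges. Its analysis shows that two random independent sets with the same coarse statistics differ on a graph with very few cycles, and that such pairs can be joined by paths of polynomial congestion. The worst-case problem remains open.
\end{abstract}

\section{Introduction}

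Let \BIS{} be the problem of approximately counting the independent sets of a bipartite graph. Dyer, Goldberg, Greenhill and Jerrum~\cite{DGGJ} showed that it is complete for a large class of counting problems under approximation-preserving reductions. Goldberg, Lapinskas and Richerby~\cite{GLR} solved it on $n$-vertex graphs in time $O(2^{0.2372n})\,\poly(1/\eps)$, by branching until the instance has a polynomial-time algorithm. Liu and Yin~\cite{LY} recently gave a randomised algorithm whose exponential term is $\exp(\widetilde O(n^{1/3}))$.

Behind this work is the question of whether polynomial time suffices. We do not answer that question for worst-case inputs. We answer it for a broad family of random inputs, which includes the standard examples on which local algorithms fail.

Write $\calI(G)$ for the set of independent sets of~$G$. Given positive \emph{activities} $\lambda=(\lambda_v)$, let $\lambda^x=\prod_{v\in x}\lambda_v$. The \emph{hard-core model} is given by
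\[
 Z(G,\lambda)=\sum_{x\in\calI(G)}\lambda^x,\qquad \mu_{G,\lambda}(x)=\lambda^x/Z(G,\lambda).
\]
An \emph{FPRAS} outputs a number in $(1\pm\eps)Z(G,\lambda)$ with probability at least $3/4$. An \emph{efficient sampler} has an output distribution within total variation distance~$\eps$ of $\mu_{G,\lambda}$. Both must run in time $\poly(n/\eps)$.

For maximum degree~$\Delta$ and a common activity~$\lambda$, there is an FPRAS up to the uniqueness threshold $\lambda_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$~\cite{Weitz,CCYZ}. Beyond it, a random regular bipartite graph has two phases, and local Markov chains take exponential time to pass between them~\cite{DFJ,MWW}. These graphs supply the gadgets in the hardness proofs of Sly~\cite{Sly} and Cai et al.~\cite{Cai}. Considerable effort has therefore gone into algorithms for them, as summarised in Table~\ref{tab}; see also~\cite{NP,Narang} for graphs with spectral or girth conditions.

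\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|}\hline
Algorithm & Graphs & Activities\\\hline
Weitz~\cite{Weitz} & degree $\Delta\ge3$ & $\lambda<\lambda_c(\Delta)$\\
Chen, Chen, Yin and Zhang~\cite{CCYZ} & degree $\Delta\ge3$ & $\lambda=\lambda_c(\Delta)$\\
Jenssen, Keevash and Perkins~\cite{JKP} & large degree $\Delta$ & $\lambda=\Omega(\log^2\Delta/\Delta)$\\
Liao, Lin, Lu and Mao~\cite{LLLM} & degree $\Delta\ge53$ & $\lambda\ge1$\\
Chen, Galanis, \v Stefankovi\v c and Vigoda~\cite{CGSV} & large degree $\Delta$ & $\lambda=\Omega(\log\Delta/\Delta)$\\
Kocurek, Oveis Gharan and Tjowasi~\cite{KOT}, with~\cite{JKP} & large degree $\Delta$ & all\\\hline
This paper (regular or biregular) & any degrees & all\\
This paper (lifts) & any base graph & all\\\hline
\end{tabular}
\caption{Polynomial-time algorithms for the hard-core model on random bipartite graphs.}\label{tab}
\end{table}

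We allow the local structure to be that of an arbitrary bipartite multigraph~$H$. An \emph{$N$-lift} of~$H$ replaces each vertex by $N$ copies, which inherit its activity, and each edge by a perfect matching between the copies of its ends. By varying $H$ and~$\lambda$ one can encode any ferromagnetic Ising model with mixed external fields, so no explicit description of the phases is available. Our main result does not need one.

\begin{theorem}\label{thm:lifts}
Fix a bipartite multigraph $H$, positive rational activities on its vertices, and $a>0$. There are an FPRAS and an efficient sampler for the hard-core model which are correct, for every~$\eps$, on all but an $O(N^{-a})$ fraction of the $N$-lifts of~$H$.
\end{theorem}

We prove this for a slightly larger family of random graphs.

\begin{defn}
A \emph{template} $\calH$ consists of a bipartite multigraph, whose vertices are called \emph{classes} and whose edges are called \emph{bundles}, together with positive integers $n_u$ for each class~$u$ and $d_{e,u},d_{e,v}$ for each bundle $e=uv$, where $n_ud_{e,u}=n_vd_{e,v}$. An \emph{$\calH$-graph of scale~$N$} has $n_uN$ vertices in class~$u$. Each has $d_{e,u}$ half-edges in each bundle $e$ at~$u$. In each bundle, the left half-edges are perfectly matched to the right half-edges. In a \emph{random} $\calH$-graph, these matchings are uniform and independent.
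\end{defn}

\begin{theorem}\label{thm:main}
Fix a template $\calH$, a positive rational activity for each class, and $a>0$. There are an FPRAS and an efficient sampler for the hard-core model which, with probability $1-O(N^{-a})$ over a random $\calH$-graph of scale~$N$, are correct on that graph for every~$\eps$.
\end{theorem}

The input specifies the classes and bundles. The exponent of the running time depends on $\calH$, on~$a$, and on upper and lower bounds for the activities. In particular, it stays bounded as the activities cross a phase transition.

\begin{cor}\label{cor:regular}
Fix degrees $\Delta_1,\Delta_2\ge1$ and a positive rational activity for each side. There are an FPRAS and an efficient sampler for the hard-core model on almost all simple $(\Delta_1,\Delta_2)$-biregular bipartite graphs.
\end{cor}

Along the way we prove the following statement about arbitrary bipartite graphs. Here $\rk(G)$ is the \emph{cycle rank}: the number of edges, minus the number of vertices, plus the number of components.

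\begin{theorem}\label{thm:paths}
For all $\Delta,\Lambda\ge1$ there is a constant $C$ with the following property. Let $G$ be a bipartite multigraph with $n\ge2$ vertices, maximum degree at most~$\Delta$ and activities in $[1/\Lambda,\Lambda]$. Let $\mu$ be its hard-core distribution and let $\ell\ge\log_2n$ be an integer. Then every $f\colon\calI(G)\to[0,1]$ satisfies
\[
 \sum_{x,y\colon \rk(G[x\sd y])\le\ell}\mu(x)\mu(y)\,|f(x)-f(y)|\ \le\ 2e^{-\ell}+C^\ell\,\calD_\mu(f),
\]
where $\calD_\mu(f)=\sum_{|z\sd z'|\le\Delta+1}\min\{\mu(z),\mu(z')\}\,|f(z)-f(z')|$.
\end{theorem}

\subsection{Proof Sketch}

We build the input graph in stages $G_0\subset G_1\subset\dots\subset G_T=G$, where $G_0$ has no edges. The algorithm is a form of simulated tempering~\cite{MP}. A state consists of a stage~$t$, a vector~$\xi$ of activities from a polynomial-size grid, and an independent set of~$G_t$. All weights are explicit. We start at stage~$0$, where exact sampling is easy, and record whether the chain ends at stage~$T$ with the target activities.

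We do not show that this chain mixes rapidly. It is enough to show that almost all of $\mu_{G,\lambda}$ is well connected to stage~$0$. We divide the vertices into boundedly many cells, and call the vector of numbers of occupied vertices in the cells the \emph{profile} of an independent set. The proof has three main steps.

\medskip\noindent\textbf{Step 1:} Show that if a profile at stage~$t$ contributes noticeably to $Z(G,\lambda)$, then some~$\xi$ makes that profile likely in~$G_t$.

\medskip\noindent\textbf{Step 2:} Show that two samples $x$ and~$y$ are very unlikely to have both the same profile and a symmetric difference of more than logarithmic cycle rank.

\medskip\noindent\textbf{Step 3:} Join pairs of logarithmic cycle rank by paths of polynomial congestion, proving Theorem~\ref{thm:paths}.

\medskip\noindent Step~1 ensures that no phase appears suddenly as edges are added. We prove it in Section~\ref{sec:fields} by convex duality. It rests on the fact, proved in Section~\ref{sec:local}, that all locally tree-like $\calH$-graphs have asymptotically the same free energy. For this we use the entropy linearisation and threshold rounding of Liu and Yin~\cite{LY}, which are related to an identity of Hazan and Jaakkola~\cite{HJ}.

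Step~2 is in Section~\ref{sec:rank}. Each component of $G_t[x\sd y]$ has a sign, and exchanging $x$ and~$y$ on it reverses the sign without changing the weight. This classical symmetry appears in disagreement percolation~\cite{BS} and in Houdayer's cluster move~\cite{Houdayer}. A counting argument shows that the two signs are unlikely to have many cycles each. When the profiles agree, the signs play symmetric roles, and a Cauchy--Schwarz type argument shows that neither has many cycles. We never locate a phase or examine its stability.

Step~3, in Section~\ref{sec:paths}, uses the complementary encoding of Jerrum and Sinclair~\cite{JS}. As in the work of Dyer, Greenhill and M\"uller~\cite{DGM}, a path temporarily vacates a small set of vertices. Naming these vertices would cost $n^{O(\log n)}$, and we have no bound on the sizes of the components that would reduce this cost. We show that $O(\log n)$ bits usually suffice.

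Section~\ref{sec:algo} sets out the algorithm and combines the three steps. Section~\ref{sec:conclusion} proves the main results.

\section{Definitions and notation}\label{sec:notation}

Graphs may have parallel edges, which form cycles of length two. We write $\Gamma[S]$ for a vertex set~$S$ together with its neighbours. Logarithms are natural unless indicated, $\Ent$ is Shannon entropy, and $h(p)=-p\log p-(1-p)\log(1-p)$.

Fix a template $\calH$ with at least one bundle, and activities $\lambda$ in $[1/\Lambda,\Lambda]$. Let $\Delta$ be the maximum degree of an $\calH$-graph, and assume $N\ge2$. Outside Section~\ref{sec:paths}, constants, including those in $O(\cdot)$ and $\poly(\cdot)$, depend only on $\calH$, $\Lambda$ and~$a$.

\paragraph{Stages and profiles.} A \emph{partial} $\calH$-graph is one in which some half-edges may be unmatched; we call these \emph{free}. Given an $\calH$-graph~$G$, take the bundles in a fixed order. For each bundle, take the vertices of its left class in a fixed order, and reveal the edges of that bundle at one vertex per step. Let $G_t$ be the partial graph after $t$ steps, and let $T=O(N)$ be the number of steps. We write $k_e$ for the number of edges of~$G_t$ in bundle~$e$, and $M_e$ for the number of free half-edges on each side of~$e$.

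A \emph{cell} of $G_t$ is the set of vertices with a given class and a given degree in~$G_t$. Counting empty cells, the number $d$ of cells is a constant. At most one bundle is partly revealed, so the vertices of a cell have equal numbers of free half-edges in each bundle. The \emph{profile} $p_t(x)\in\mathbb Z^d$ lists the sizes of the intersections of~$x$ with the cells. For activities $\xi$ that are constant on cells, we write $\xi^p$ for the value of $\xi^x$ when $x$ has profile~$p$.

For random $G$, let $\E_t$ denote expectation given the set of free half-edges of~$G_t$. Under this conditioning, the other half-edges are matched uniformly and independently in each bundle. Let
\[
 \overline Z_t(\xi)=\E_t\,Z(G_t,\xi),\qquad Y_t(\xi)=\E_t\big[Z(G_t,\xi)^2\big].
\]
Let $\pi(M,i,j)=\binom{M-i}{j}/\binom Mj$. This is the probability that a uniform matching between two $M$-sets has no edge from a given $i$-set to a given $j$-set. The probability that a given set is independent in~$G_t$ is a product of such terms and depends only on its profile. Hence $\overline Z_t(\xi)$ can be computed in polynomial time.

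Let $a_e(p)$ and $b_e(p)$ be the numbers of left and right free half-edges of bundle~$e$ at a set with profile~$p$. Both are linear in~$p$. Given $G_t$, a set in $\calI(G_t)$ with profile~$p$ is independent in~$G$ with probability
\[
 Q_t(p)=\prod_e\pi\big(M_e,a_e(p),b_e(p)\big).
\]
Write $\phi(s)=s\log s$. If $a_e+b_e\le M_e$ for all~$e$, Stirling's formula gives $\log Q_t(p)=\Psi_t(p)+O(\log N)$, where
\begin{equation}\label{eq:Psi}
 \Psi_t(p)=\sum_e\big(\phi(M_e-a_e)+\phi(M_e-b_e)-\phi(M_e)-\phi(M_e-a_e-b_e)\big).
\end{equation}
A non-negative vector $p$ is \emph{$\beta$-interior} if $a_e(p)+b_e(p)\le(1-\beta)M_e$ for all~$e$. Each summand of~\eqref{eq:Psi} is homogeneous of degree one in $(M_e,a_e,b_e)$. On the $\beta$-interior cone its partial derivatives are $O(\log(1/\beta))$, so it is Lipschitz there.

\paragraph{Pairs of independent sets.} For independent sets $x,y$ of a bipartite graph~$G$, let $O=x\cap y$ and $D=x\sd y$. Then $O$ is independent and $D\cap\Gamma[O]=\emptyset$. Each component of $G[D]$ has either its left vertices in~$x$ and its right vertices in~$y$, or the reverse. We call these components \emph{positive} and \emph{negative}, and write $D^+$ and $D^-$ for their unions. All choices of signs are possible. Thus, if $G[D]$ has $\kappa(D)$ components,
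\begin{equation}\label{eq:pairs}
 Z(G,\lambda)^2=\sum_{O\in\calI(G)}\ \sum_{D\subseteq V(G)\setminus\Gamma[O]}(\lambda^O)^2\lambda^D\,2^{\kappa(D)}.
\end{equation}

\begin{lemma}\label{lem:empty}
Let $x,y$ be independent hard-core samples from a graph with maximum degree at most~$\Delta$ and activities at most~$\Lambda'$. Let $\beta'=1/(4\Delta(1+2\Lambda')^2)$. With probability at least $1-e^{-\beta's/4}$, at least $\beta's$ of any given $s$ edges have no end in $x\cup y$.
\end{lemma}
\begin{proof}
The edges contain a matching of size at least $s/(2\Delta)$. Given $x$ and $y$ at all other vertices, an edge has no end in $x\cup y$ with probability at least $(1+2\Lambda')^{-2}$. Apply Chernoff's bound.
\end{proof}

From now on, $\beta$ is the value of $\beta'$ for $\Lambda'=\Lambda$.

\section{The free energy of locally tree-like graphs}\label{sec:local}

Let $\Phi$ be the infimum of $N^{-1}\log Z(G,\lambda)$ over all $N$ and all $\calH$-graphs $G$ of scale~$N$. Writing $B=e^{\Phi N}$, every $\calH$-graph of scale~$N$ satisfies
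\begin{equation}\label{eq:lower}
 Z(G,\lambda)\ge B.
\end{equation}
A sequence of partial $\calH$-graphs with scales $N_m\to\infty$ is \emph{tree-like} if, for each fixed~$g$, all cycles of length at most~$g$ can be destroyed by deleting $o(N_m)$ edges.

\begin{lemma}\label{lem:local}
Every tree-like sequence $(F_m)$ of $\calH$-graphs has $\log Z(F_m,\lambda)\le(\Phi+o(1))N_m$.
\end{lemma}
\begin{proof}
We first show that $\Phi$ is approached by graphs of arbitrarily large girth. This is the standard argument with 2-lifts; see Csikv\'ari~\cite{Csikvari}, and Ruozzi~\cite{Ruozzi} for the inequality for general lifts. A 2-lift $\widetilde G$ of an $\calH$-graph $G$ is an $\calH$-graph of twice the scale. Given an independent set of $\widetilde G$, let $O$ and $D$ be the sets of vertices of~$G$ with two and one occupied copies, respectively. Each component of $G[D]$ can be occupied in at most two ways, so~\eqref{eq:pairs} gives $Z(\widetilde G,\lambda)\le Z(G,\lambda)^2$. If $G$ has girth~$g$, then no lift has smaller girth. A random 2-lift preserves the expected number of $g$-cycles, while the trivial lift doubles it. So some 2-lift has fewer $g$-cycles, and repeated lifting increases the girth.

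It therefore suffices to take a large integer~$R$ and an $\calH$-graph $G^*$ of scale $N^*$ and girth greater than $2R+2$, and to prove that
\begin{equation}\label{eq:compare}
 \frac{\log Z(G^*,\lambda)}{N^*}\ge\frac{\log Z(F_m,\lambda)}{N_m}-O(h(\delta))-o(1),\qquad\delta=\Delta/\sqrt R.
\end{equation}

\medskip\noindent\textbf{A local rule on $F_m$.} Give each vertex $v$ a label $(\tau_v,U_v)$, uniform in $[0,1]^2$. Process the vertices in increasing order of~$\tau$. Let $p_v$ be the hard-core probability that $v$ is occupied given the earlier decisions, and let $X_v=\mathbf 1[U_v\le p_v]$. Given~$\tau$, the vector $X$ has the hard-core distribution. Let $\psi(u)=\log((1-u)/u)$, so that $\int_0^p\psi=h(p)$. The chain rule for entropy gives
\begin{equation}\label{eq:score}
 \log Z(F_m,\lambda)=\sum_v\E\big[(\psi(U_v)+\log\lambda_v)X_v\big].
\end{equation}
Let $X_v^r$ be obtained from $X_v$ by integrating out all labels outside the ball $B_r(v)$. Replacing $X_v$ by $X^r_v$ leaves each term of~\eqref{eq:score} unchanged. Like $X_v$, the function $X_v^r$ is \emph{causal}: for fixed~$\tau$, it depends on $U_w$ only if $\tau_w\le\tau_v$.

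The sequence $(X_v^r)_r$ is a martingale in $[0,1]$, so some $r<R$ satisfies $\sum_v\|X_v^{r+1}-X_v^r\|_2^2\le|V(F_m)|/R$. For an edge $uv$, condition the inequality $X_u+X_v\le1$ on the labels in $B_r(u)\cup B_r(v)$. This set lies between $B_r(u)$ and $B_{r+1}(u)$, and likewise for~$v$. Hence
\[
 \E(X_u^r+X_v^r-1)_+\le\|X_u^{r+1}-X_u^r\|_2+\|X_v^{r+1}-X_v^r\|_2.
\]
By Cauchy--Schwarz, the sum over all edges is at most $\delta|V(F_m)|$.

\medskip\noindent\textbf{Moving the rule to $G^*$.} Label $G^*$ in the same way. A \emph{chart} of a subtree of $G^*$ is a homomorphism to $F_m$ which preserves classes and bundles and is injective on the edges at each vertex. Call a vertex of $F_m$ \emph{clean} if its ball of radius~$R$ induces a tree. All but $o(N_m)$ vertices are clean. For $v\in V(G^*)$ and a chart $\varphi$ of $B_r(v)$, evaluate $X^r_{\varphi(v)}$ on the labels carried over by~$\varphi$ if $\varphi(v)$ is clean, and take the value~$0$ otherwise. Let $\overline X_v$ be the average over all charts. It is causal.

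The number of ways to extend a chart across a new edge depends only on the template and the subtree. So, for an edge $uv$ of~$G^*$, a uniform chart of $B_r(u)\cup B_r(v)$ restricts to uniform charts of the two balls, and sends $uv$ to a uniform edge of its bundle. If both ends of that edge are clean, the chart is injective. Otherwise one of the two values is zero. By convexity,
\begin{align}
 \sum_{uv\in E(G^*)}\E(\overline X_u+\overline X_v-1)_+&\le\delta|V(G^*)|,\label{eq:viol}\\
 \frac1{N^*}\sum_{v\in V(G^*)}\E\big[(\psi(U_v)+\log\lambda_v)\overline X_v\big]&=\frac{\log Z(F_m,\lambda)}{N_m}+o(1).\label{eq:score2}
\end{align}

\medskip\noindent\textbf{Rounding.} Choose $\theta$ uniformly from $[0,1]$. Let $X'_v=\mathbf 1[\overline X_v>\theta]$ on the left side of $G^*$, and $X'_v=\mathbf 1[\overline X_v>1-\theta]$ on the right. Since $\psi$ is decreasing, its integral over any set of measure~$p$ is at most $h(p)$. By causality and the chain rule,
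\[
 \Ent(X')\ge\sum_v\Ent\big(X'_v\mid\theta,\tau,(U_w)_{\tau_w<\tau_v}\big)\ge\sum_v\E[\psi(U_v)X_v']=\sum_v\E[\psi(U_v)\overline X_v].
\]
Form an independent set $x$ by deleting the left end of each edge with both ends in~$X'$. By~\eqref{eq:viol}, the deleted set has expected size at most $\delta|V(G^*)|$, and so has entropy at most $h(\delta)|V(G^*)|$. Gibbs' inequality $\log Z(G^*,\lambda)\ge\Ent(x)+\E\log\lambda^x$ and~\eqref{eq:score2} now give~\eqref{eq:compare}.
\end{proof}

The next lemma lets us apply Lemma~\ref{lem:local} to expectations.

\begin{lemma}\label{lem:extend}
Let $(F_m)$ be a tree-like sequence of partial $\calH$-graphs. Extend $F_m$ by matching prescribed sets of free half-edges uniformly at random in each bundle. Let $f_m$ be a function of the outcome with $0\le f_m\le e^{O(N_m)}$ and $\E f_m\ge e^{-O(N_m)}$. Then some tree-like sequence of outcomes has $f_m\ge\frac12\E f_m$ for all large~$m$.
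\end{lemma}
\begin{proof}
Fix $g$ and $\delta$, and add the edges one at a time. Except for the last $\delta N_m$ in each bundle, each closes a cycle of length at most~$g$ with conditional probability $O_{g,\delta}(1/N_m)$. The probability that $\delta N_m$ of them do so is at most $2^{O(N_m)}\big(O_{g,\delta}(1/N_m)\big)^{\delta N_m}=e^{-\omega(N_m)}$. This remains true when $g\to\infty$ and $\delta\to0$ sufficiently slowly. These outcomes contribute less than $\frac12\E f_m$, and any sequence of the other outcomes is tree-like.
\end{proof}

\section{Choosing activities that make a profile likely}\label{sec:fields}

Fix a stage~$t$ and its free half-edges. Let $Z_q$ be the number of independent sets of $G_t$ with profile~$q$, and let $Y(q,q')=\E_t[Z_qZ_{q'}]$. A \emph{mixture} is a probability distribution $\theta$ on pairs $(q,q')$ with $Y(q,q')>0$. We write
\[
 \bar q(\theta)=\tfrac12\sum\theta(q,q')\,(q+q'),\qquad\sigma(\theta)=\tfrac12\sum\theta(q,q')\log Y(q,q').
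\]

\begin{lemma}\label{lem:mix}
If $\theta$ is a rational mixture and $\bar q=\bar q(\theta)$ is $0$-interior, then
\[
 \sigma(\theta)+\log\lambda^{\bar q}+\Psi_t(\bar q)\le\Phi N+O(\log N).
\]
\end{lemma}
\begin{proof}
A pair $(x,y)$ gives each vertex one of four colours, according to which of the two sets contain it. Classify pairs by the colour counts in each cell, and by the $4\times4$ table of colour pairs on the edges of each bundle. There are $\poly(N)$ types. The expected number of pairs of one type is a product of multinomial coefficients, one for each cell, and of one factor for each bundle. That factor is the multinomial coefficient of the table divided by those of its row sums and column sums. By Stirling's formula, the logarithm of this expectation is within $O(\log N)$ of a function of the type which is homogeneous of degree one.

Now make every cell $j$ times as large. Considering only the $j$-fold multiple of the largest type, we get
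\[
 \log\E[Z_{jq}Z_{jq'}]\ge j\big(\log Y(q,q')-O(\log N)\big)-o(j)\qquad(j\to\infty).
\]
By Lemma~\ref{lem:extend}, a tree-like sequence of partial graphs achieves this bound. Let $m$ be a large common multiple of the denominators of~$\theta$. For each $(q,q')$, take two copies of the partial graph with $j=m\theta(q,q')$. The disjoint union of all these graphs has scale $2mN$, and it has at least $\exp\big(2m(\sigma(\theta)-O(\log N))-o(m)\big)$ independent sets with profile $2m\bar q$.

Match all of its free half-edges at random. Each of these sets stays independent with probability $\exp(2m\Psi_t(\bar q)-o(m))$. Lemma~\ref{lem:extend} therefore gives a tree-like sequence of $\calH$-graphs with
\[
 \log Z\ge2m\big(\sigma(\theta)+\log\lambda^{\bar q}+\Psi_t(\bar q)-O(\log N)\big)-o(m).
\]
By Lemma~\ref{lem:local}, the left side is at most $2m\Phi N+o(m)$. Let $m\to\infty$.
\end{proof}

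For a constant $\Lambda_1\ge\Lambda$, let $\Xi$ consist of the entries of $\lambda$ and the multiples of $1/N$ in $[1/\Lambda_1,\Lambda_1]$.

\begin{lemma}\label{lem:fields}
The constant $\Lambda_1$ can be chosen so that, for every stage $t$ and every $\beta$-interior profile~$p$, some $\xi\in\Xi^d$ satisfies
\[
 \frac{\xi^p}{\sqrt{Y_t(\xi)}}\ge\frac{\lambda^pQ_t(p)}{\poly(N)\,B}.
\]
For $t=T$ we may take $\xi=\lambda$.
\end{lemma}
\begin{proof}
For $t=T$ we have $Q_T=1$ and $\Psi_T=0$. Applying Lemma~\ref{lem:mix} to each single pair $(q,q')$ gives $Y_T(\lambda)\le\poly(N)B^2$, as required.

For general~$t$, we claim that there is a constant $K$ such that every mixture satisfies
\begin{equation}\label{eq:lip}
 \sigma(\theta)-K\|\bar q(\theta)-p\|_1\le\Phi N-\log\lambda^p-\Psi_t(p)+O(\log N).
\end{equation}
By continuity we may take $\theta$ rational. Call a bundle $e$ \emph{crowded} if $a_e(\bar q)+b_e(\bar q)>(1-\beta/2)M_e$. As $p$ is $\beta$-interior, a crowded bundle has $M_e=O(\|\bar q-p\|_1)$. So the cells with free half-edges in crowded bundles have total size $s=O(\|\bar q-p\|_1)$.

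Form a mixture $\theta'$ by setting the coordinates of these cells to zero in every profile. Deleting these cells from an independent set is at most $2^s$-to-one, so $\sigma(\theta')\ge\sigma(\theta)-s\log2$. The vector $\bar q(\theta')$ is $(\beta/2)$-interior and within distance~$s$ of~$\bar q$. Lemma~\ref{lem:mix} for $\theta'$ and the Lipschitz property of $\Psi_t$ now give~\eqref{eq:lip}.

By the minimax theorem, the maximum of the left side of~\eqref{eq:lip} equals
\[
 \min_{\zeta\in[-K,K]^d}\ \max_{q,q'}\Big(\tfrac12\log Y(q,q')+\big\langle\zeta,\tfrac12(q+q')-p\big\rangle\Big).
\]
Take a minimising $\zeta$, and let $\xi_i$ be $e^{\zeta_i}$ rounded up to a multiple of $1/N$. Rounding changes each $\xi^q$ by a bounded factor. Summing over the $\poly(N)$ pairs $(q,q')$ proves the lemma with $\Lambda_1=\max\{\Lambda,e^K+1\}$.
\end{proof}

\section{Bounding the cycle rank when profiles agree}\label{sec:rank}

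Fix a stage~$t$, its free half-edges, and $\xi\in\Xi^d$. The \emph{mass} of a property of pairs is $\E_t\sum\xi^x\xi^y/Y_t(\xi)$, where the sum is over pairs in $\calI(G_t)^2$ with that property. The total mass is~$1$.

Consider the 2-core of $G_t[D]$. A \emph{ring} is a component of it which is a cycle. A \emph{branch vertex} has degree at least three in the 2-core. A \emph{stub} is a half-edge of the 2-core at a branch vertex, and its \emph{sort} is its bundle and side. A \emph{link} is a path in the 2-core between branch vertices, possibly equal, whose internal vertices have degree two there.

\subsection{Rings, and stubs of both signs}

\begin{lemma}\label{lem:kernel}
For every $r\ge0$, the following hold.
\begin{enumerate}[(i)]
\item Pairs with at least $r$ rings have mass at most $\poly(N)2^{-r}$.
\item For each sort, pairs with at least $r$ stubs of that sort in each of $D^+$ and $D^-$ have mass at most $\poly(N)e^{-r/6}$.
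\end{enumerate}
\end{lemma}
\begin{proof}
Fix $O$ and $D$, and consider the outcomes for $G_t$ with no edge from $O$ to $O\cup D$. They are equally likely. By~\eqref{eq:pairs}, it suffices to divide them into blocks so that, in each block, the average number of sign choices with the property is at most the stated fraction of the average of $2^{\kappa(D)}$.

For (i), a block consists of all ways of rematching the half-edges of the rings within their bundles. Match them one at a time. At each step at most one partner closes a cycle, so the number $\rho$ of rings satisfies $\E4^\rho\le\prod_e\prod_{i\le k_e}(1+3/i)=\poly(N)$. Hence $\E[2^\rho\mathbf 1_{\rho\ge r}]\le\poly(N)2^{-r}$. The other components are fixed throughout the block, and (i) follows.

For (ii), detach all links from their stubs, and reattach them by any sort-preserving bijection between link ends and stubs. This preserves the vertices of the 2-core, the stubs and the links, so the resulting outcomes form a block. Each arises from the same number of bijections, since the only ambiguity is a permutation of the one-edge links within a bundle. Components without branch vertices are fixed. It is therefore enough to bound the expected number of ways to sign the \emph{nodes} (branch vertices and links) which have the property and are consistent with a uniform bijection.

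The \emph{type} of a node is the multiset of sorts of its stubs or ends. Fix the number of positive nodes of each type, in one of $\poly(N)$ ways. Let $\alpha_z$ be the positive fraction of the type of node~$z$. There are at most $\exp\sum_zh(\alpha_z)$ such signings. Suppose there are $s_j$ stubs of sort~$j$, of which $s_j^+$ are positive. A signing can be consistent only if $s_j^+$ link ends of sort~$j$ are positive as well. In that case it is consistent with probability
\[
 \prod_j\binom{s_j}{s_j^+}^{-1}\le\poly(N)e^{-S},\qquad S=\sum_js_j\,h(s_j^+/s_j).
\]
By concavity of $h$, the sum of $h(\alpha_z)$ over branch vertices, counted once for each stub, is at most~$S$. The same holds for links, counted once for each end. A branch vertex has at least three stubs and a link has two ends, so $\sum_zh(\alpha_z)\le S/3+S/2$. The expected number of consistent signings is thus at most $\poly(N)e^{-S/6}$. Finally $S\ge r$, because $h(p)\ge\min\{p,1-p\}$.
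\end{proof}

\subsection{Using the symmetry between the signs}

\begin{lemma}\label{lem:rank}
There is a constant $c>0$ such that the following holds whenever $\ell\ge1$ and each $k_e$ is either zero or at least~$\ell$. The pairs with $p_t(x)=p_t(y)$ and $\rk(G_t[x\sd y])>\ell$ have mass at most $\poly(N)e^{-c\ell}$.
\end{lemma}
\begin{proof}
Call a quantity \emph{negligible} if it is at most $\poly(N)e^{-\Omega(\ell)}$, and ignore bundles with $k_e=0$. The cycle rank is at most the number of rings plus the number of links. By Lemma~\ref{lem:kernel}(i) and the symmetry between $x$ and~$y$, we need only consider pairs for which $D^+$ has at least $r=\Omega(\ell)$ stubs of one fixed sort. We may also fix the four colour counts in each cell. Since the profiles agree, $D^+$ and $D^-$ have the same size in every cell.

Fix vertex sets $x,y$ with these counts. A \emph{pattern} on $D^+$ is a partial matching, within bundles, of the non-free half-edges at~$D^+$. Its \emph{size} $m=(m_e)$ lists its number of edges in each bundle. If $D^+$ has $i_e$ left and $j_e$ right non-free half-edges in bundle~$e$, the number of patterns of size~$m$ is
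\[
 \nu(m)=\prod_e\binom{i_e}{m_e}\binom{j_e}{m_e}m_e!.
\]
Let $\alpha(m)$ be the number of these with at least $r$ stubs of the fixed sort. The same two functions count patterns on~$D^-$.

Suppose that bundle $e$ has $i'_e$ left and $j'_e$ right non-free half-edges outside $x\cup y$. Prescribe patterns on $D^+$ and $D^-$ with total size~$s$. We count the ways to match the rest of bundle~$e$ so that every other edge has an end outside $x\cup y$. Exactly $z_e(s)=i'_e+j'_e-k_e+s_e$ edges have both ends outside, and the number of ways is $i'_e!\,j'_e!/z_e(s)!$. Let $g(s)=\prod_e1/z_e(s)!$, which is zero if some $z_e(s)<0$.

It remains to show, for each $m$ and $m'$, that the mass
\[
 W=W_*\,\alpha(m)\,\nu(m')\,g(m+m')
\]
is negligible, where $W_*$ depends only on the colour counts. Assume $W>0$. Write $z_e=z_e(m+m')$ and $\delta_e=|m_e-m'_e|$. Take $\beta'$ from Lemma~\ref{lem:empty} with $\Lambda'=\Lambda_1$, and let $0<\gamma\le(\beta')^2/4$ be a small constant.

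\medskip\noindent\textbf{Case 1: some $z_e<\beta'k_e$.} Then $W$ is negligible by Lemma~\ref{lem:empty}.

\medskip\noindent\textbf{Case 2: some $\delta_e^2>\gamma\ell k_e$.} The logarithm of the $e$th factor of $\nu$ has second differences at most $\log(m_e/(m_e+1))\le-1/k_e$. So replacing $m_e$ and $m'_e$ by the floor and ceiling of their average multiplies $\nu(m)\nu(m')$ by at least $\exp((\delta_e^2-1)/(4k_e))$. It leaves $g(m+m')$ unchanged. The resulting mass is at most~$1$, so $W\le e^{(1-\gamma\ell)/4}$.

\medskip\noindent\textbf{Case 3: neither of these holds.} Then $\delta_e\le\sqrt\gamma\,k_e\le z_e/2$ for every~$e$, and so
\[
 \frac{g(m+m')^2}{g(2m)\,g(2m')}=\prod_e\frac{(z_e+\delta_e)!\,(z_e-\delta_e)!}{(z_e!)^2}\le\prod_e\exp(2\delta_e^2/z_e)\le e^{O(\gamma\ell)}.
\]
Therefore
\[
 W^2\le e^{O(\gamma\ell)}\cdot\big(W_*\,\alpha(m)^2g(2m)\big)\cdot\big(W_*\,\nu(m')^2g(2m')\big).
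\]
The last factor is a mass, so it is at most~$1$. The middle factor is the mass of a set of pairs with $r$ stubs of the fixed sort in both $D^+$ and~$D^-$. By Lemma~\ref{lem:kernel}(ii), it is at most $\poly(N)e^{-r/6}$. Thus $W$ is negligible if $\gamma$ is small enough.
\end{proof}

\section{Paths between independent sets when the cycle rank is small}\label{sec:paths}

This section proves Theorem~\ref{thm:paths}. Here constants depend only on $\Delta$ and~$\Lambda$, and $(x,y)$ has distribution $\mu\times\mu$. By~\eqref{eq:pairs}, adding a vertex outside $\Gamma[O]$ to $D$ changes the probability of $(O,D)$ by a factor between $1/\chi$ and~$\chi$, where $\chi=2^\Delta\Lambda$.

\subsection{Forests}

\begin{lemma}\label{lem:forest}
In the setting of Theorem~\ref{thm:paths}, the pairs for which $G[x\sd y]$ is a forest contribute at most $e^{-\ell}+e^{O(\ell)}\calD_\mu(f)$ to the sum.
\end{lemma}
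\begin{proof}
Consider any $(O,D)$ and any path $P=u_0\dots u_k$ in $G[D]$. A \emph{side vertex} is a vertex of $\Gamma[P]\setminus(P\cup\Gamma[O])$. Its \emph{level} is the least $i$ for which it is adjacent to~$u_i$. For a side vertex~$w$, let $b(w)$ be one plus the total size of the components of $G[D\setminus\Gamma[P]]$ adjacent to~$w$. Let
\[
 s_i=i+\sum\{b(w): w\in D\text{ is a side vertex of level less than }i\}.
\]
A side vertex $w$ of level $i$ is \emph{large} if $b(w)\ge s_i$. The numbers $b(w)$ do not depend on which side vertices belong to~$D$. So, once we know which side vertices below level~$i$ belong to~$D$, we can identify the large vertices of level~$i$.

Now suppose $G[D]$ is a forest, and root each tree at its least vertex. A \emph{root path} runs from a vertex $u_0$ to its root. For such a path, the side vertices in $D$ are the children of path vertices that are not on the path. For each of them, $b(w)$ is the size of its subtree. For $i\ge1$, $s_i$ is the size of the subtree at $u_{i-1}$. A large vertex of $D$ at level~$i$ forces $s_{i+1}\ge2s_i+1$. Hence $D$ contains at most $\Delta\log_2(n+1)\le2\Delta\ell$ large vertices.

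Call such an $(O,D)$ \emph{exceptional} if some root path has at least $K\ell$ large vertices outside~$D$, where $K$ is a sufficiently large integer constant.

\medskip\noindent\textbf{Claim.} The probability that $(O,D)$ is exceptional is at most $e^{-\ell}$.

\medskip\noindent\textit{Proof:} For each exceptional $(O,D)$, fix such a path~$P$, and add any $\ell$ of those large vertices to~$D$. This gives at least $K^\ell$ sets~$D'$, each with $\Pr(O,D')\ge\chi^{-\ell}\Pr(O,D)$.

We bound the number of sets $D$ that give one $(O,D')$. The graph $G[D']$ has cycle rank at most $\Delta\ell$, so it has at most $n^22^{\Delta\ell}$ paths. Given~$P$, we recover $D$ by going through the levels in increasing order. We need one bit for each vertex of $D'$ that is large with respect to~$D$, and there are at most $(2\Delta+1)\ell$ of these. The probability in question is therefore at most $(\chi/K)^\ell n^22^{(3\Delta+1)\ell}\le e^{-\ell}$. This proves the claim.

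\medskip
Take a non-exceptional pair $(x,y)$. List the trees in order of their roots, and list each in depth-first preorder, visiting children in increasing order of subtree size and breaking ties by vertex number. Let $S_i$ consist of the first $i$ vertices. Let $X_i$ be the set of vertices outside $S_i$ whose parents are in~$S_i$. Define
\[
 z_i=\big((y\cap S_i)\cup(x\setminus S_i)\big)\setminus X_i,\qquad
 z_i'=\big((x\cap S_i)\cup(y\setminus S_i)\big)\setminus X_i.
\]
Every edge of $G[D]$ leaving $S_i$ ends in $X_i$, so both sets are independent. We have $z_0=x$ and $z_{|D|}=y$. The sets $z_{i-1}$ and $z_i$ differ only at the $i$th vertex and its children, so $|z_{i-1}\sd z_i|\le\Delta+1$.

Let $i\ge1$ and let $P$ be the root path from the $i$th vertex. Each vertex of $X_i$ is a child of $u_0$ or a later sibling of some~$u_j$. In either case it is large. Thus $|X_i|\le2\Delta\ell$, and
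\begin{equation}\label{eq:weights}
 \mu(x)\mu(y)\le\Lambda^{2\Delta\ell}\mu(z_i)\mu(z_i').
\end{equation}

The pair $(z_i,z_i')$ determines $O$ and $D\setminus X_i$. The latter induces a forest containing~$P$, so $P$ is determined by its ends. We recover $X_i$ level by level, using one bit for each large vertex outside $D\setminus X_i$. There are at most $(K+2\Delta)\ell$ of these. We then know $D$, $i$ and $S_i$, and hence $x$ and $y$ outside~$X_i$. A vertex of $X_i$ is in $x$ exactly when its parent is in~$y$. So each $(z,z')$ arises from at most $n^22^{(K+2\Delta)\ell}=e^{O(\ell)}$ triples $(x,y,i)$.

Apply the triangle inequality along each path, use~\eqref{eq:weights}, and sum over~$z'$. The non-exceptional pairs contribute at most
\[
 e^{O(\ell)}\sum_{|z\sd z''|\le\Delta+1}\mu(z)\,|f(z)-f(z'')|\le e^{O(\ell)}\calD_\mu(f).\qedhere
\]
\end{proof}

\subsection{The proof of the theorem}

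\begin{proof}[Proof of Theorem~\ref{thm:paths}]
Go through $D$ in increasing order, and keep each vertex unless it forms a cycle with those already kept. Let $D_0$ be the kept set. Each vertex of $D\setminus D_0$ lies on a cycle that contains no other such vertex, so $|D\setminus D_0|\le\rk(G[D])$.

Let $J$ be the set of vertices $v\notin D_0\cup\Gamma[O]$ which form a cycle with the vertices of $D_0$ preceding~$v$. The sets $D$ that give $(O,D_0)$ are exactly those with $D_0\subseteq D\subseteq D_0\cup J$. Given $(O,D_0)$ and the status of the rest of~$J$, each vertex of $J$ lies in $D$ with probability at least $1/(1+\chi)$. By Chernoff's bound there is a constant $K'$ such that $|J|>K'\ell$ and $|D\setminus D_0|\le\ell$ hold together with probability at most $e^{-\ell}$.

For every other pair of cycle rank at most~$\ell$, delete the vertices of $D\setminus D_0$ from $x$ and~$y$ one at a time. This preserves $(O,D_0)$. So each intermediate pair is reached from at most $3^{K'\ell}$ pairs, each at most $\Lambda^\ell$ times as likely as it is. The deletions therefore contribute $e^{O(\ell)}\calD_\mu(f)$. The final pairs contribute at most $3^{K'\ell}\Lambda^\ell$ times the sum in Lemma~\ref{lem:forest}. Applying that lemma with a large constant multiple of $\ell$ bounds this by $e^{-\ell}+e^{O(\ell)}\calD_\mu(f)$.
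\end{proof}

\section{Approximating the partition function}\label{sec:algo}

\subsection{The algorithm}

A \emph{layer} is a pair $(t,\xi)$ with $0\le t\le T$ and $\xi\in\Xi^d$. The state space $\Omega$ consists of the triples $(t,\xi,x)$ with $x\in\calI(G_t)$, and has weights
\[
 w(t,\xi,x)=\xi^x/\overline Z_t(\xi).
\]
Let $\Omega_0$ be the set of states with $t=0$. Each of its layers is a product distribution of total weight~$1$. So $W_0=w(\Omega_0)=|\Xi|^d$, and we can sample from $\Omega_0$ in proportion to~$w$.

\medskip\noindent\textbf{Algorithm $\Temper(G,L)$:} \emph{The input is an $\calH$-graph $G$ and a positive integer~$L$.}
\begin{enumerate}[(i)]
\item Choose a state from $\Omega_0$ in proportion to $w$.
\item Repeat the following $L$ times, where $(t,\xi,x)$ is the current state.
\begin{enumerate}[(a)]
\item With probability $1/2$, do nothing.
\item With probability $1/4$, choose a fresh state as in (i) if $t=0$, and do nothing if $t>0$.
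\item Otherwise, choose a uniform layer $(t',\xi')$ and a uniform set $X$ of at most $\Delta+1$ vertices. If $x\sd X\in\calI(G_{t'})$, move to $(t',\xi',x\sd X)$ with probability $\min\{1,w(t',\xi',x\sd X)/w(t,\xi,x)\}$.
\end{enumerate}
\item Return the current state.
\end{enumerate}

Each step takes polynomial time. All probabilities are rational, so they can be simulated with fair bits up to negligible error. The transition matrix $P$ is lazy and reversible with respect to~$w$. For $f\colon\Omega\to[0,1]$, let
\[
 \calD(f)=\sum_{u,v\in\Omega}w(u)P(u,v)\,|f(u)-f(v)|,\qquad\bar f=\frac1{W_0}\sum_{u\in\Omega_0}w(u)f(u).
\]

\subsection{Good graphs}

Let $\omega_t(x)=\lambda^xQ_t(p_t(x))$ if $x\in\calI(G_t)$, and $\omega_t(x)=0$ otherwise. For each vertex set~$x$, this is a martingale as the edges of a random $\calH$-graph are revealed.

\begin{defn}\label{def:good}
Let $A=N^{a+C}$ for a large constant~$C$. An $\calH$-graph $G$ is \emph{good} if the following hold for all $s\le t$ and all $\xi\in\Xi^d$.
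\begin{enumerate}[(G1)]
\item $Z(G_t,\xi)\le A\,\overline Z_t(\xi)$.
\item For all profiles $p$ and $p'$, the set $R=\{x\in\calI(G_t):p_s(x)=p,\ p_t(x)=p'\}$ satisfies $\sum_{x\in R}\omega_T(x)\le A\sum_{x\in R}\omega_t(x)$.
\item For every integer $\ell\le N$ to which Lemma~\ref{lem:rank} applies at stage~$s$,
\[
 \sum\xi^x\xi^y\,\frac{\omega_t(x)}{\omega_s(x)}\le A\,e^{-c\ell}\,Y_s(\xi).
\]
Here $\xi$ refers to the cells of $G_s$, and the sum is over $x,y\in\calI(G_s)$ with $\omega_s(x)>0$, $p_s(x)=p_s(y)$ and $\rk(G_s[x\sd y])>\ell$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:good}
A random $\calH$-graph is good with probability at least $1-N^{-a}$.
\end{lemma}
\begin{proof}
There are $\poly(N)$ inequalities, and by Markov's inequality each fails with probability at most $\poly(N)/A$. For (G1), we condition on the free half-edges at stage~$t$. For (G2), we condition on $G_t$ and use the martingale property. For (G3), the ratio $\omega_t(x)/\omega_s(x)$ has expectation~$1$ given $G_s$, and we then apply Lemma~\ref{lem:rank}.
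\end{proof}

\subsection{Connecting the last stage to the first}

Write $\mu=\mu_{G,\lambda}$, and give measure zero to sets outside $\calI(G)$.

\begin{lemma}\label{lem:flow}
There is a constant $C_0$ with the following property. Let $G$ be good, let $0<\eta<1/2$, and suppose that $\ell=\lceil C_0\log(N/\eta)\rceil\le N$. Then every $f\colon\Omega\to[0,1]$ satisfies
\[
 \sum_x\mu(x)\,|f(T,\lambda,x)-\bar f|\le\poly(N)\,\eta+\poly(N/\eta)\,\calD(f).
\]
\end{lemma}
\begin{proof}
Each bundle is revealed in at least $N$ steps. Divide these into blocks of between $\ell$ and $2\ell$ steps, and let $0=t_0<\dots<t_k=T$ be the block boundaries. At these stages, every $k_e$ and $M_e$ is either zero or at least~$\ell$. For $x\in\calI(G)$, let
\[
 S_i=\{y\in\calI(G_{t_i}):p_{t_i}(y)=p_{t_i}(x)\},\qquad R_i=S_{i-1}\cap S_i.
\]
Call $x$ \emph{typical} if every $p_{t_i}(x)$ is $\beta$-interior and every $\mu(R_i)\ge\eta$. The number $M_e-a_e-b_e$ counts the unrevealed edges of bundle~$e$ with no end in~$x$. Also, each $R_i$ has only $\poly(N)$ possible values. So, by Lemma~\ref{lem:empty}, the sets that are not typical have measure at most $\poly(N)(e^{-\beta\ell/4}+\eta)\le\poly(N)\eta$.

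Fix a typical~$x$, and write $\omega^{(i)}=\omega_{t_i}(x)$. By (G2) and~\eqref{eq:lower},
\begin{equation}\label{eq:size}
 \omega^{(i)}|S_i|\ge\eta B/A\qquad\text{and}\qquad\omega^{(i)}|R_i|\ge\eta B/A.
\end{equation}
Let $\xi_i$ be given by Lemma~\ref{lem:fields} for the profile $p_{t_i}(x)$, with $\xi_k=\lambda$. Since $\overline Z_t\le\sqrt{Y_t}$, each $y\in S_i$ has
\begin{equation}\label{eq:each}
 w(t_i,\xi_i,y)\ge\frac{\xi_i^y}{\sqrt{Y_{t_i}(\xi_i)}}\ge\frac{\omega^{(i)}}{\poly(N)\,B}.
\end{equation}
From one boundary to the next, each $(M_e,a_e,b_e)$ changes by $O(\ell)$. The Lipschitz property of~\eqref{eq:Psi} therefore gives $\omega^{(i)}\ge\omega^{(i+1)}/\poly(N/\eta)$. It follows that
\begin{equation}\label{eq:heavy}
 S_i,\ R_i\text{ and }R_{i+1}\text{ each have weight at least }1/\poly(N/\eta)\text{ in layer }(t_i,\xi_i).
\end{equation}
Write $f_i(y)=f(t_i,\xi_i,y)$, and say that a quantity is \emph{small} if it is at most $2\eta+\poly(N/\eta)\calD(f)$.

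\medskip\noindent\textbf{Claim.} If $R$ is $S_i$, $R_i$ or $R_{i+1}$, then the average of $|f_i(y)-f_i(y')|$ over $R\times S_i$ is small.

\medskip\noindent\textit{Proof:} Let $j=i+1$ if $R=R_{i+1}$, and $j=i$ otherwise. Apply (G3) with $s=t_i$ and $t=t_j$. By~\eqref{eq:each} and~\eqref{eq:size}, the fraction of $R\times S_i$ with $\rk(G_{t_i}[y\sd y'])>\ell$ is at most
\[
 \frac{\poly(N)\,e^{-c\ell}B^2}{\omega^{(j)}|R|\cdot\omega^{(i)}|S_i|}\le\poly(N)\,e^{-c\ell}\eta^{-2}.
\]
This polynomial does not depend on $C_0$, so the fraction is at most $\eta$ when $C_0$ is large.

Let $\mu_i$ be the hard-core distribution of the layer. By (G1) and~\eqref{eq:heavy}, the weight of the layer lies between $1/\poly(N/\eta)$ and~$A$. Hence $\mu_i(R)\mu_i(S_i)\ge1/\poly(N/\eta)$, and move~(c) gives $\calD_{\mu_i}(f_i)\le\poly(N/\eta)\calD(f)$. Choose $\ell'=O(\log(N/\eta))$ with $\ell'\ge\max\{\ell,\log_2|V(G)|\}$ and $2e^{-\ell'}\le\eta\,\mu_i(R)\mu_i(S_i)$. As $\mu_i$ is constant on~$S_i$, Theorem~\ref{thm:paths} with parameters $\ell'$ and $\Lambda_1$ shows that the remaining pairs contribute at most $\eta+\poly(N/\eta)\calD(f)$. This proves the claim.

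\medskip
Let $m_i$ be the average of $f_i$ on $S_i$. By the claim, $m_i$ differs by a small amount from the average of $f_i$ on $R_{i+1}$, and $m_{i+1}$ differs by a small amount from the average of $f_{i+1}$ on $R_{i+1}$. The average of $|f_i-f_{i+1}|$ on $R_{i+1}$ is small, by~\eqref{eq:heavy} and move~(c) with $X=\emptyset$. Similarly, $|m_0-\bar f|$ is small by~\eqref{eq:heavy} and move~(b). So $|m_k-\bar f|$ is at most a sum of $O(N)$ small quantities.

Finally, $\mu$ is constant on each possible set $S_k$, and these sets are disjoint. The claim with $R=S_k$ shows that the sum of $\mu(x)|f_k(x)-m_k|$ over typical $x$ is small. Adding the bounds proves the lemma.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

It remains to deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:good}, we may assume that $G$ is good. Then $W=w(\Omega)\le\poly(N)$ by (G1). Let $\eta=\eps/N^{C_1}$ for a large constant~$C_1$. If the integer $\ell$ of Lemma~\ref{lem:flow} exceeds~$N$, then $2^{|V(G)|}\le\poly(N/\eps)$, and we count and sample by enumeration. Assume otherwise.

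Let $f_0$ be the indicator of $\Omega_0$, and let $f=P^Lf_0$, which takes values in $[0,1]$. By reversibility, $\Temper(G,L)$ returns each state $u$ with probability $w(u)f(u)/W_0$. The eigenvalues of $P$ lie in $[0,1]$, and $s^{2L}(1-s)\le1/L$ on that interval. Using the inner product with weights~$w$, we obtain
\[
 \langle f,(I-P)f\rangle\le\frac{W_0}L,\qquad\bar f=\frac{\langle f_0,P^Lf_0\rangle}{W_0}\ge\frac{W_0}W.
\]
The second inequality follows by projecting $f_0$ onto the constant functions. By Cauchy--Schwarz, $\calD(f)\le\sqrt{2WW_0/L}$. Taking $C_1$ large, and then $L=\poly(N/\eps)$ large, Lemma~\ref{lem:flow} gives
\begin{equation}\label{eq:final}
 \sum_x\mu(x)\,|f(T,\lambda,x)-\bar f|\le\eps\bar f/10.
\end{equation}

The returned state lies in $\Omega_0$ with probability $r_0=\bar f$. By~\eqref{eq:final}, it lies in layer $(T,\lambda)$ with probability
\[
 r_1=\Big(1\pm\frac\eps{10}\Big)\frac{Z(G,\lambda)}{W_0\,\overline Z_T(\lambda)}\,\bar f.
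\]
Lemma~\ref{lem:fields} gives $\overline Z_T(\lambda)\le\poly(N)B$. With~\eqref{eq:lower}, this shows that $r_0$ and $r_1$ are both at least $1/\poly(N)$. So $\poly(N/\eps)$ independent runs give estimates $\hat r_0$ and $\hat r_1$ which, with probability at least $9/10$, both have relative error at most $\eps/10$. The FPRAS returns $W_0\overline Z_T(\lambda)\,\hat r_1/\hat r_0$.

The sampler returns the independent set from the first run that ends in layer $(T,\lambda)$. By~\eqref{eq:final}, its distribution is within $\eps/2$ of~$\mu$. We stop after $\poly(N)\log(2/\eps)$ runs and return the empty set if none succeeds, which adds at most $\eps/2$ to the error.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lifts} and Corollary~\ref{cor:regular}]
The lifts of $H$ are the $\calH$-graphs for the template with every $n_u$ and $d_{e,u}$ equal to~$1$. Biregular graphs come from a template with two classes and one bundle. In that model the probability of being simple is bounded away from zero as $N\to\infty$, and all simple graphs are equally likely~\cite{Wormald}.
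\end{proof}

The randomness of the graph is used through its first two moments, which match the true partition function up to polynomial factors. This is not available for sparse Erd\H{o}s--R\'enyi bipartite graphs, whose local structure fluctuates, and our proof does not cover them. The exponent of the running time also grows with the base graph, so taking $H=G$ says nothing about worst-case \BIS. Whether that problem has an FPRAS remains open.

\end{document}
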